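\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{dfn}{Definition}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\g{\mathfrak g}\def\hg{\widehat{\mathfrak g}}\def\h{\mathfrak h}
\def\n{\mathfrak n}\def\m{\mathfrak m}
\def\Fo{\mathcal H}\def\M{\mathcal M}\def\T{\mathcal T}\def\W{\mathcal W}
\def\LL{\mathcal L}\def\K{\mathcal K}\def\OO{\mathcal O}\def\R{\mathcal R}
\def\hD{\widehat D}\def\Ba{B_{\rm aff}}\def\La{\Lambda}\def\la{\lambda}
\def\te{\tilde e}\def\tf{\tilde f}\def\ot{\otimes}
\def\wt{\operatorname{wt}}\def\ind{\operatorname{ind}}
\def\Hom{\operatorname{Hom}}

\title{Semi-infinite monomial bases for affine Lie algebras\\
of all untwisted types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We extend the Feigin--Miwa monomial bases from $\widehat{sl}_2$ to every
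untwisted affine Lie algebra, at every level and for every integrable
highest weight. The monomials are labeled by paths in a Kirillov--Reshetikhin
crystal. We prove that the required crystals exist and are perfect in all types.
\end{abstract}

\section{Introduction}

At level one, the integrable modules of $\widehat{gl}_2$ have bases of
semi-infinite wedges. Feigin and Miwa \cite{FM} found a level $k$ version
of this fact. They multiply the $\widehat{sl}_2$ vertex operators with values
in $\C^{k+1}$ by a bosonic vertex operator, chosen so that the Fourier
coefficients $\varphi_{a,n}$ of the products commute or anticommute. They show
that the monomials
\begin{equation}\label{FM}
\varphi_{a_1,n_1}\varphi_{a_2,n_2}\cdots,\qquad
n_{j+1}-n_j\ge k-\min(a_j,k-a_{j+1}),
\end{equation}
with a prescribed tail form a basis of $L(\La)\ot\Fo$. Here $L(\La)$ is an
integrable irreducible module of level $k$ and $\Fo$ is a Fock space.

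In this paper we replace $sl_2$ by an arbitrary simple Lie algebra $\g$.
Choose any node $r$ of its Dynkin diagram. The role of $\C^{k+1}$ is played by
the level $k$ Demazure module $D$ of the $r$-th fundamental coweight. If the
coweight is minuscule, $D$ is an irreducible $\g$-module. In general it is
reducible and the corresponding fields are not all primary. Allowing this
is what brings in $E_8$, $F_4$ and $G_2$.

The Fourier coefficients of these fields are indexed by $\hD=D\ot\C[z,z^{-1}]$.
We construct a weight basis of $\hD$, labeled by a set $\Ba$, and an
integer-valued function $H$ on $\Ba\ot\Ba$. Let $\Phi_b$ be the operator
corresponding to $b\in\Ba$. Our main result, Theorem \ref{MAIN}, says that
\emph{for every dominant weight $\La$ of level $k$ the monomials
\begin{equation}\label{MON}
\Phi_{b_0}\Phi_{b_{-1}}\Phi_{b_{-2}}\cdots,\qquad H(b_{t-1}\ot b_t)\le0,
\end{equation}
with a prescribed tail form a basis of $L(\La)\ot\Fo$.}

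The set $\Ba$ is the affinized crystal of the Kirillov--Reshetikhin module
$W^{r,c_rk}$, where $c_r=2/(\alpha_r,\alpha_r)$, and $H$ is its energy function.
Hatayama et al.\ \cite{HKOTY} conjectured that this crystal exists and is perfect
of level $k$. We need this conjecture, and we need a global basis in order to pass
to $q=1$. Theorem \ref{KR} proves both for all $\g$, $r$ and $k$. As usual in
this subject, the crystal base is obtained up to signs.

The proof has three steps. First, we show that the invariant form on a
Kirillov--Reshetikhin module is positive definite. Second, we map the module to a
Demazure module by a vertex operator that respects the lattices at $q=0$. This
produces the crystal and the global basis. Third, we derive
normal-ordering rules from the global basis, show that the monomials
(\ref{MON}) span, and compare characters.

Let us indicate the related work. Li \cite{Li} extended the algebras of
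\cite{FM} and their representation theory to other types, but left out the monomial
bases. We know of no later treatment of them. Semi-infinite bases made of
currents go back to \cite{FS}; see \cite{P} and the references there for
$A_n^{(1)}$ and $B_2^{(1)}$, and \cite{BJT} for spanning sets in type $D_4^{(1)}$.
A $q$-wedge construction from perfect crystals is given in \cite{KMPY}. It assumes
a global basis, and is carried out for several level one cases and for
$\widehat{sl}_2$. Our use of the energy function follows \cite{FM,KMPY}.

Kirillov--Reshetikhin crystals were constructed in
\cite{KMN2,K2,OS,N,BS,NS}. These papers leave open two nodes of $E_7$, five of $E_8$
and one of $F_4$. Perfectness is known in the nonexceptional types \cite{FOS}
and in some exceptional cases, such as the minuscule nodes of $E_6$ and $E_7$
\cite{Hi}. The comparison with Demazure crystals was made for fundamental modules
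in \cite{K3} and, assuming that the crystals exist, in \cite{FSS}. Our positivity
argument adapts the complementary series argument of Tadi\'c \cite{T} for
Speh representations. The lattice estimate in Proposition \ref{PI} follows
\cite{DJO}. We do not treat twisted affine algebras, and for $W^{r,m}$ with
$c_r\nmid m$ we prove only positivity.

Since $\g=sl_2$ is the case of \cite{FM}, we assume that $\g$ has rank at least $2$.

\section{Vertex operator algebra $A$}

\subsection{Definition of $A$}

Let $I_0$ be the set of nodes of $\g$ and $I=I_0\cup\{0\}$. We identify $\h$ with
$\h^*$ by the form for which long roots have square length $2$. We write
$X_n=X\ot t^n\in\hg$. Let $\W_0\subset\W$ be the finite and affine Weyl groups,
and $w_0$ the longest element of $\W_0$.

Fix $k\ge1$ and $r\in I_0$, and set
\[
\la=c_r\varpi_r,\qquad \ell=c_rk,\qquad \mu=k\La_0+k\la .
\]
Thus $(\la,\alpha_i)=\delta_{ir}$ for $i\in I_0$. Twisting by the translation $t_\la$
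turns $L(\La)$ into $L(\sigma\La)$, up to a shift of grading, where $\sigma$ is a
diagram automorphism. The dominant weight $\La^*$ in $\W\mu$ equals $k\La_j$
modulo $\delta$, where $j=\sigma(0)$.

Let $u\in L(\La^*)$ be a vector of weight $\mu$, and let $D=U(\g[t])u$.
By \cite{FL}, the defining relations of $D$ are
\begin{equation}\label{DREL}
\begin{gathered}
\n^+[t]u=0,\qquad (h\ot t^n)u=\delta_{n0}k(\la,h)u\quad(h\in\h),\\
f_iu=0\quad(i\ne0,r),\qquad f_r^{\ell+1}u=0,\qquad(f_r\ot t)u=0.
\end{gathered}
\end{equation}
We subtract $k\La_0$ from all weights in $D$, so that $\wt u=k\la$. The space
$\hD=D\ot\C[z,z^{-1}]$, with $\wt z=\delta$, is an integrable level zero $\hg$-module by
\[
X_m(z^nx)=\sum_{i\ge0}\binom mi z^{m+n-i}X_ix .
\]

Let $\Fo_\kappa$ be the Fock space of the algebra $[a_m,a_n]=m\delta_{m+n,0}$ with vacuum
$|\kappa\rangle$ and $a_0=\kappa$. Set
\[
p=\sqrt{-k(\la,w_0\la)},\qquad N=k(\la,\la)+p^2,\qquad \gamma_n=\la_n+pa_n .
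\]
The number $N$ is an integer because $\la-w_0\la$ lies in the coroot lattice.
For $\La$ dominant of level $k$ and $\kappa$ with $(\la,\La)+p\kappa\in\Z$, put
\[
\M=\bigoplus_{s\in\Z}\M_s,\qquad \M_s=L(\sigma^s\La)\ot\Fo_{\kappa+sp}.
\]

\begin{dfn}
$A$ is the space $\M$ for $\La=k\La_0$ and $\kappa=0$.
\end{dfn}

We quote the following from the theory of simple current extensions
\cite{DLM,Li}. The space $A$ is a vertex operator superalgebra whose $s$-th summand has
parity $sN$, and every $\M$ is an $A$-module. For $x\in D$ write the field of
$x\ot|p\rangle\in A$ as
\[
\Phi_x(\zeta)=\sum_{n\in\Z}\Phi(z^nx)\zeta^{-n}.
\]
Then
\begin{equation}\label{VO}
\Phi_u(\zeta)=\exp\Bigl(\sum_{n>0}\frac{\gamma_{-n}}n\zeta^n\Bigr)\,
\tau\,\zeta^{\gamma_0}\exp\Bigl(-\sum_{n>0}\frac{\gamma_n}n\zeta^{-n}\Bigr).
\end{equation}
Here $\tau:\M_s\to\M_{s+1}$ is the bijection given by the twist by $t_\la$ and the
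shift of the vacuum. It commutes with $\gamma_n$ for $n\ne0$, raises $\gamma_0$ by $N$,
and takes extremal vectors to extremal vectors.

\subsection{Properties of $A$}

(a) The commutator formula gives $[X_m,\Phi(x)]=\Phi(X_mx)$ for $x\in\hD$.

(b) Replacing $\kappa$ by $\kappa+1/p$ multiplies $\Phi_x(\zeta)$ by $\zeta$. So a
relation among the $\Phi(x)$ that holds on all $\M$ remains true when
every $\Phi(x)$ is replaced by $\Phi(z^{\pm1}x)$.

(c) Let $d$ act on $\M_s$ as $-L_0+sN/2$ plus a constant. Then $\Phi(x)$ has weight
$\wt x$. We denote by $\omega_s$ the highest weight vector of $\M_s$ and by
$\La^{(s)}$ its weight, and we choose the constant so that $\La^{(0)}=\La$.
As a $\hg$-module, $\M_s$ is a sum of copies of $L(\La^{(s)}-n\delta)$ with $n\ge0$.
For $\M=A$ we have $\La^{(1)}=\La^*$ and
\begin{equation}\label{VAC}
\Phi(x)\omega_0=x\ot|p\rangle\quad(x\in D),\qquad \Phi(zD[z])\omega_0=0 .
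\end{equation}

\begin{prop}\label{COMM}
The operators $\Phi(x)$, $x\in\hD$, commute if $N$ is even and anticommute if $N$ is odd.
\end{prop}
\begin{proof}
Let $u^-\in D$ have weight $kw_0\la$. On vectors of $A$ with $\h$-weight $\nu$ and
charge $\kappa$ we have $L_0\ge(\nu,\nu)/2k+\kappa^2/2$. Both $u\ot|p\rangle$ and
$u^-\ot|p\rangle$ have $L_0=N/2$. Their $n$-th product has $L_0=N-n-1$, while the
lower bound for it is $k|\la+w_0\la|^2/2+2p^2=N$. So the product vanishes for
$n\ge0$, and $\Phi_u$ supercommutes with $\Phi_{u^-}$.

By (a), the $x\in D$ such that $\Phi_x$ supercommutes with $\Phi_u$ form an
$\n^+[t]$-submodule. It contains $u^-$, so it is $D$. Likewise, the $x$ such that
$\Phi_x$ supercommutes with all $\Phi_{x'}$ form a $\g[t]$-submodule, and it contains $u$.
\end{proof}

\subsection{Intertwiners}

Let $X$ be an integrable module, let $\La$ and $\La+\nu$ be dominant, and let $v$ be the
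highest weight vector of $L(\La)$. Taking the coefficient of the highest weight vector
in the image of $v\ot X$ gives the standard isomorphism
\begin{equation}\label{HOM}
\Hom\bigl(L(\La)\ot X,L(\La+\nu)\bigr)\simeq
\Bigl(X\Big/\sum_{i\in I}f_i^{\langle h_i,\La\rangle+1}X\Bigr)_\nu^* .
\end{equation}
The same holds for quantum groups \cite{DJO}.

\begin{prop}\label{INT}
Let $\La,\La'$ be dominant of level $k'\le k$. The space
$\Hom(L(\La)\ot\hD,L(\La'))$ is one-dimensional if $k'=k$ and
$\La'\in\La^{(1)}+\Z\delta$. It is zero otherwise.
\end{prop}
\begin{proof}
An intertwiner $\Psi$ is determined by
$\Psi_u(\zeta)=\sum_n\Psi(\,\cdot\,\ot z^nu)\zeta^{-n}$. The subalgebra $\widehat{sl}_2$
of the root $\alpha_r$ acts at level $c_rk'$. By (\ref{DREL}), it generates from the
$z^nu$ the loop module $\C^{\ell+1}[z,z^{-1}]$. For this loop module the right side of
(\ref{HOM}) vanishes at levels less than $\ell$. So $\Psi=0$ if $k'<k$.

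Let $k'=k$. Write $\Psi_u(\zeta)=\Gamma_-Y(\zeta)\Gamma_+$, where $\Gamma_\mp$ are the
two exponentials of (\ref{VO}) with $\la_n$ in place of $\gamma_n$. By (\ref{DREL}),
$\Psi_u(\zeta)$ commutes with the currents $f_i(\eta)$ for $i\ne0,r$, and
$(\eta-\zeta)[f_r(\eta),\Psi_u(\zeta)]=0$. Moving the currents past $\Gamma_\pm$, we find
\[
[f_i(\eta),Y(\zeta)]=0\quad(i\ne0,r),\qquad
\eta f_r(\eta)Y(\zeta)=-\zeta Y(\zeta)f_r(\eta).
\]
Hence each coefficient of $Y(\zeta)(-\zeta)^{-\la_0}$ is a map from the $t_\la$-twist of
$L(\La)$ to $L(\La')$ that commutes with $\h$ and with all $f_i\ot t^n$, $i\in I_0$.
A weight-preserving map of integrable $sl_2$-modules that commutes with $f$ also
commutes with $e$. So each coefficient commutes with $[\hg,\hg]$, and by
homogeneity at most one of them is nonzero. Thus $\Psi=0$ unless
$\La'\equiv\sigma\La$ modulo $\delta$, and $\Psi$ is unique up to a scalar.

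A nonzero $\Psi$ is obtained from $\Phi$ by taking the matrix element between the
bosonic vacua and composing with a power of $z$.
\end{proof}

\section{Crystal and global basis of $\hD$}

We follow the conventions of \cite{K3} for $U=U_q(\hg)$, writing $q$ for $q_s$. In
particular $\Delta(e_i)=e_i\ot t_i^{-1}+1\ot e_i$. Let $U_\Z$ and $U_\Q$ be the forms over
$\Z[q^{\pm1}]$ and $\Q[q^{\pm1}]$. We write $V(\La)$ for the irreducible module,
$B(\La)$ for its crystal, and $u_\La\in B(\La)$ for the highest element. A
\emph{prepolarization} is a symmetric form for which distinct weight spaces are
orthogonal and $e_i$ is adjoint to $q_i^{-1}t_i^{-1}f_i$. It is a \emph{polarization}
if it is positive definite for small $q>0$.

\subsection{Positivity}

Let $W_1$ be the fundamental module of the node $r$ \cite{K2}, and let a subscript
$a$ denote the twist by the spectral parameter $a$. The Kirillov--Reshetikhin module
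$W_m=W^{r,m}$ is the submodule of
\begin{equation}\label{FUS}
(W_1)_{q_r^{1-m}}\ot(W_1)_{q_r^{3-m}}\ot\cdots\ot(W_1)_{q_r^{m-1}}
\end{equation}
generated by the product $u$ of the vectors of weight $\varpi_r$. The following facts
are collected in \cite[\S2]{NS}. The module $W_m$ is simple, its weights lie in the
convex hull of $\W_0m\varpi_r$, and $m\varpi_r$ has multiplicity one. It has a
nondegenerate prepolarization with $(u,u)=1$, which is a polarization for $m=1$. Let
\[
K_\Z=\{f/g\ ;\ f\in\Z[q^{\pm1}],\ g\in\Z[q],\ g(0)=1\}.
\]
On $K_\Z U_\Z u$ the form takes values in $K_\Z$.

We also use two results of Hernandez \cite[\S4, \S6]{He}.
\begin{itemize}
\item[(H1)] Write the highest monomial of the $q$-character of $W_m$ as
${\bf m}=Y_{r,q_r^{1-m}}\cdots Y_{r,q_r^{m-1}}$. Every other monomial is
${\bf m}A_{r,q_r^m}^{-1}$ times a product of factors $A_{i,b}^{-1}$.
\item[(H2)] Put $X(a)=(W_m)_a\ot(W_m)_{a^{-1}}$. For one of the two values
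$a_0=q_r^{\pm1}$, the module $X(a_0)$ is generated by $u\ot u$, and its simple quotient is
$W_{m+1}\ot W_{m-1}$.
\end{itemize}

\begin{prop}\label{POS}
The prepolarization of $W_m$ is a polarization for every $m$.
\end{prop}
\begin{proof}
Assume this for $m$, and specialize $q$ to a small positive transcendental number.
We claim that $X(a)$ is simple for real $a$ with $q_r<a<q_r^{-1}$. It is enough to
show that its $q$-character has only one dominant monomial. If $a^2\notin q^\Z$, this
follows from (H1), since the two factors involve disjoint sets of variables.
Suppose $a^2\in q^\Z$, and multiply the highest monomial of $X(a)$ by
$A^{-1}_{r,a^{\pm1}q_r^m}$. By the bound on $a$, the rightmost variable in the product is
$Y^{-1}_{r,a^{\pm1}q_r^{m+1}}$. So the product is right-negative. Further factors
$A_{i,b}^{-1}$ preserve this property, and the claim follows from (H1).

Let $R(a):X(a)\to X(a^{-1})$ be the intertwiner that fixes $u\ot u$. It is rational in
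$a$, and it is regular wherever $u\ot u$ generates $X(a)$. The product form pairs
$X(a)$ with $X(a^{-1})$ invariantly. Hence $(x,R(a)x')$ is an invariant form on $X(a)$.
For $q_r<a<q_r^{-1}$ it is symmetric and nondegenerate, because $X(a)$ is simple. At
$a=1$ we have $R(1)=1$, so the form is positive definite. By continuity it is
positive definite on the whole interval and positive semidefinite at $a_0$.

At $a_0$ its radical is the maximal proper submodule. It therefore induces a positive
definite invariant form on $W_{m+1}\ot W_{m-1}$. This module is simple, so the form
is the product form. Restrict it to $W_{m+1}\ot u$.
\end{proof}

From now on $W=W_\ell$. Let $M=W[z,z^{-1}]$ be its affinization, with the induced
polarization, and put $M_\Q=U_\Q[z^{\pm1}]u$. We record three more properties.

(W1) For $0\le m\le\ell$, the weight space of $M_\Q$ of weight $k\la-m\alpha_r+n\delta$ is
$\Q[q^{\pm1}]z^nf_r^{(m)}u$. Indeed, the corresponding weight spaces of $W$ form an
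evaluation module for the node $r$, so they are one-dimensional. The vector
$f_r^{(m)}u$ is not divisible in $M_\Q$, since in the product of global bases of
(\ref{FUS}) one of its coefficients is a power of $q$.

(W2) $M$ has a bar involution that fixes $u$ and commutes with $z$. Indeed, twisting
(\ref{FUS}) by the bar involution reverses the factors and inverts the parameters,
which gives (\ref{FUS}) again.

(W3) We have $\dim W\le\dim D$. If equality holds, then $M_\Q$ specializes at $q=1$ to
$\hD$. Indeed, after a rescaling of $t$, the classical limit of $W$ is generated by a
vector that satisfies (\ref{DREL}) with $t-1$ in place of $t$ \cite{C}.

\subsection{An extremal vector}

We do not yet have a crystal, but Proposition \ref{POS} gives a substitute. Let $\F$ be
the field of real Puiseux series in $q$, with valuation ring $\OO$ and maximal ideal $\m$.
Let $X$ be one of the polarized modules $M$, $V(\La)$, $V(\La)\ot M$. Set
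\[
\LL(X)=\{x\in\F\ot X\ ;\ (x,x)\in\OO\},\qquad X^0=\LL(X)/\m\LL(X).
\]
Then $X^0$ is a real inner product space, and $(V(\La)\ot M)^0=V(\La)^0\ot M^0$.

Any two nodes of $I$ span a diagram of finite type. Under the corresponding subalgebra,
$\F\ot X$ is an orthogonal sum of finite-dimensional irreducible modules. Normalize
their highest weight vectors to have length one, and take the union of their global
bases. This is a basis of $\LL(X)$. Its image in $X^0$ is an orthonormal basis, and is a
union of highest weight crystals for the two nodes. We call it a \emph{rank two basis}.

It follows that $\te_i$ and $\tf_i$ act on $X^0$ as mutually adjoint operators of norm at
most one, and that they obey the tensor product rule. Kashiwara's action of $\W$ on
crystals extends linearly to an isometric action $g\mapsto S_g$ on $X^0$.

Let $\T=V(k\La_0)\ot M$ and let $v$ be the highest weight vector of $V(k\La_0)$. Let
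$y\in\T^0$ be the class of $v\ot u$. Its weight is $\mu$. Let $w$ be the shortest element
of $\W$ with $w\La^*=\mu$, and put $J=I\setminus\{j\}$. The real roots orthogonal to
$\mu$ are the $\alpha-(\alpha,\la)\delta$, where $\alpha$ is a root of $\g$. So the stabilizer
$\W_\mu=w\W_Jw^{-1}$ projects isomorphically onto $\W_0$. It is generated by the $s_i$ with
$i\ne0,r$ and by the reflection in $\delta-\alpha_r$.

\begin{prop}\label{EXT}
The vector $y'=S_w^{-1}y$ is annihilated by $\te_i$ for all $i\in I$.
\end{prop}
\begin{proof}
We regard a root $\alpha+n\delta$ as the affine function $(\alpha,\xi)+n$ of
$\xi\in\h_{\mathbb R}$. We identify $g\in\W$ with the image of the fundamental alcove under
$g$. Then $\la$ is the only fixed point of $\W_\mu$, and the alcoves whose closures
contain $\la$ form the coset $w\W_J$.

Call the edge $\{g,gs_i\}$ \emph{good} if $S_g^{-1}y$ is annihilated by $\te_i$ or by $\tf_i$.
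This condition is symmetric in the two ends. Let $\K$ be the set of alcoves that can be
joined to $1$ by good edges.

\emph{Step 1: $\K$ is convex.}
We first show that a braid move takes a good gallery to a good gallery. Expanding in a
rank two basis, we reduce to the following statement about a finite rank two crystal.
If an element is good along a reduced word of the longest element, then it is extremal.

To see this, note that such a gallery meets one of any two opposite chambers. So at
some vertex of the gallery the weight is dominant or antidominant. If this vertex is an
inner one, both of its edges are good, and the element there is highest or lowest. If
it is an end, we may assume that the gallery starts at the dominant weight. Then every
step is $\tf_i^{\max}$. Applying $\tf_i^{\max}$ along a reduced word of the longest
element always gives the lowest element \cite{K1}. In both cases the element is extremal.

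By Tits' theorem, any gallery can be turned into any minimal gallery with the same
ends by braid moves and cancellations. Hence every minimal gallery between two alcoves
of $\K$ is good. In particular, the union of the closed alcoves of $\K$ is a convex set.

\emph{Step 2: some good edges.}
Consider the unbounded region
\[
C=\{\xi\ ;\ (\alpha,\xi)<1\text{ for all roots $\alpha$ of $\g$ with }(\alpha,\la)>0\}.
\]
A minimal gallery from $1$ to an alcove in $C$ crosses only walls of positive roots
$g\alpha_i=\alpha+n\delta$ with $(\alpha,\la)\ge0$. At each such crossing, $\te_i$ annihilates
both $S_g^{-1}u_{k\La_0}$ and $S_g^{-1}u$. By induction the gallery is good, and
\[
S_g^{-1}y=S_g^{-1}u_{k\La_0}\ot S_g^{-1}u\qquad\text{for all alcoves $g$ in $C$}.
\]
In particular $\K$ is infinite, and it contains $s_i$ for $i\ne0,r$.

The wall of $\delta-\alpha_r$ carries a facet of $C$. To see this, take $(\alpha_r,\xi)=1$
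and $(\alpha_i,\xi)\ll0$ for $i\ne0,r$. So there are an alcove $g$ in $C$ and an index $i$
with $g\alpha_i=\delta-\alpha_r$. The first factor of $S_g^{-1}y$ is the top of an
$i$-string of length $c_rk$. The second is the bottom of an $i$-string of length $\ell$.
These lengths are equal, so $\te_iS_g^{-1}y=0$. Thus $\K$ contains $g$ and also its mirror
image in this wall.

\emph{Step 3: symmetry.}
The group $\W_\mu$ fixes $y$, since it is generated by reflections in roots orthogonal to
$\wt y$. So left multiplication by $\W_\mu$ preserves good edges. By Step 2, each of our
generators of $\W_\mu$ maps some alcove of $\K$ into $\K$. Hence $\W_\mu$ preserves $\K$.

Average an interior point of $\K$ over $\W_\mu$. By Step 1 the result, which is $\la$, is an
interior point. Therefore $w\W_J\subset\K$, and the edges $\{w,ws_i\}$ with $i\in J$ are good.
Since $\K$ is infinite, some edge $\{g,gs_j\}$ with $g\in w\W_J$ is good as well, and for
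this $g$ we have $S_g^{-1}y=y'$. So for every $i$ either $\te_i$ or $\tf_i$ annihilates $y'$.
The weight of $y'$ is dominant, so $\te_iy'=0$.
\end{proof}

Let $v_\mu\in V(\La^*)$ be the global basis vector of weight $\mu$.

\begin{prop}\label{PI}
There is a $U$-linear map $\pi:\F\ot\T\to\F\ot V(\La^*)$ such that
$\pi(\LL(\T))\subset\LL(V(\La^*))$ and $\pi(v\ot u)=v_\mu$.
\end{prop}
\begin{proof}
We work over $\F$. Put $\nu=\La^*-k\La_0$ and $m_i=\langle h_i,k\La_0\rangle$. By Proposition
\ref{EXT} and the tensor product rule, $y'=u_{k\La_0}\ot b$, where $b\in M^0_\nu$ is a unit
vector and $\te_i^{m_i+1}b=0$ for all $i$.

For a subspace $E\subset M_\nu$, let $E^0$ be the image of $E\cap\LL(M)$ in $M^0$. It has the
same dimension as $E$. Put $E_i=M_\nu\cap f_i^{m_i+1}M$. Then $b$ is orthogonal to each
$E_i^0$. Both $E_i$ and $E_{i'}$ are spanned by parts of the rank two basis for $\{i,i'\}$.
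Hence $(E_i\cap E_{i'})^0=E_i^0\cap E_{i'}^0$, and the orthogonal projections onto the $E_i^0$
commute. So $M_\nu^0$ has a basis adapted to all the $E_i^0$ at once. It follows that the complex
\[
\bigoplus_{i<i'}E_i\cap E_{i'}\longrightarrow\bigoplus_iE_i\longrightarrow M_\nu
\]
becomes exact in the middle after reduction modulo $\m$. Ranks can only drop under
reduction, and exactness forces them not to drop. Thus $(\sum E_i)^0=\sum E_i^0$, and $b$
lifts to a vector $x\in\LL(M)$ orthogonal to $\sum E_i$.

By (\ref{HOM}), the functional $(x,\cdot)$ defines a map $\pi$. Let $\chi:\T\to\F$ be the
coefficient of the highest weight vector in $\pi$. It vanishes on every $f_i\T$. If
$a\in\LL(V(k\La_0))$ is a weight vector with $e_ia=0$, then the tensor product theorem for
$sl_2$ gives
\[
f_i^{(n)}a\ot\LL(M)\subset a\ot\LL(M)+f_i\T .
\]
The lattice of $V(k\La_0)$ is spanned by $v$ and by such vectors $f_i^{(n)}a$ with $n>0$.
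By induction on the weight, $\chi(\LL(\T))=\chi(v\ot\LL(M))=\OO$.

Every nonzero weight vector of $V(\La^*)^0$ is sent to a nonzero multiple of
$u_{\La^*}$ by some product of the $\te_i$. Since $\pi$ commutes with the $\te_i$, it follows
that $\pi$ preserves the lattices. Modulo $\m$ we have $\pi(y')=u_{\La^*}$, and so
$\pi(y)=S_wu_{\La^*}$. Finally, rescale $\pi$ by a unit of $\OO$.
\end{proof}

\subsection{The crystal}

Let $u^-\in M$ and $v^-\in V(\La^*)$ be the extremal vectors obtained from $u$ and $v_\mu$ by
the action of $w_0$. Then $\pi(v\ot u^-)=v^-$. The quantum Demazure module $U^+v^-$ is
spanned by a part $\{G(c)\}_{c\in B_D}$ of the global basis, and this part is also a basis
of $U^+_\Q v^-$ \cite{K1}. It specializes to a basis of $D$.

We use that $P(v\ot x)=v\ot Px$ for $P\in U^+$, and we put
$\pi_n=\pi\circ(1\ot z^{-n})$.

\begin{prop}\label{CRY}
There are $P_c\in U^+_\Z$, $c\in B_D$, such that the vectors $z^nx_c$, where
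$x_c=P_cu^-$ and $n\in\Z$, form a basis of $M$ and of $\LL(M)$. Their classes form a
crystal pseudobase. Moreover,
\begin{equation}\label{TRI}
\pi_n(v\ot z^nx_c)\equiv c\pmod\m,\qquad \pi_n(v\ot z^{n'}x_c)=0\quad(n'>n).
\end{equation}
\end{prop}
\begin{proof}
Let $T_i$ be Lusztig's operator $T'_{i,1}$ \cite[5.2]{Lu}. If $e_i\eta=0$ and
$\langle h_i,\wt\eta\rangle=m$, then
\[
e_i^{(n)}T_if_i^{(a)}\eta=(-1)^aq_i^{a(m-a+1)}
\begin{bmatrix}a+n\\ n\end{bmatrix}_if_i^{(m-a-n)}\eta .
\]
This is zero unless $n\le m-a$, and then the coefficient has order at least $a$ in $q_i$.
So $e_i^{(n)}T_i$ preserves $\LL(X)$. On $X^0$ it acts as $\tf_i^{m-n}$ on the tops of the
strings and as zero on their other elements. In particular it has norm at most one.

Let $g=s_{i_1}\cdots s_{i_l}$ be a reduced word for the shortest element with
$g\La^*=w_0\mu$. Then
\begin{equation}\label{PBW}
e_{i_1}^{(n_1)}T_{i_1}\cdots e_{i_l}^{(n_l)}T_{i_l}=P\,T_g,
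\end{equation}
where $P\in U^+_\Z$ is a PBW monomial \cite[Ch.~40--41]{Lu}. Applying
$\te_{i_1}^{\max},\dots,\te_{i_l}^{\max}$ in turn takes any $c\in B_D$ to $u_{\La^*}$ \cite{K1}.
So we can choose the exponents so that (\ref{PBW}) sends $u_{\La^*}$ to $c$. Call the
resulting monomial $P_c$. Since $T_g$ sends the highest weight vector to $v^-$, we have
$P_cv^-\equiv c$. This gives the first part of (\ref{TRI}). The second part holds because
$w_0\mu+n\delta$ is not a weight of $V(\La^*)$ for $n>0$.

If $\beta$ is a positive root with $(w_0\mu,\beta)<0$, then also $(\wt u^-,\beta)<0$.
Hence $u^-=T_gu'$ for an extremal vector $u'$ whose class is a unit vector, and each
$T_i$ in this product acts on the top of a string. So $x_c$ is the image of $u'$ under
(\ref{PBW}). It lies in $\LL(M)$, and its class has length at most one.

The maps $\pi_n$ preserve the lattices. By (\ref{TRI}), the classes of the $z^nx_c$ are
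therefore linearly independent. So $\dim W\ge\dim D$. By (W3) equality holds, and the classes
form a basis of $M^0$. Their Gram matrix is positive definite and integral, with diagonal
entries at most one. Hence they are orthonormal.

Quantum integers are units in $K_\Z$, so $K_\Z U_\Z[z^{\pm1}]u$ is stable under $\te_i$ and
$\tf_i$. The image of one of our classes under $\te_i$ or $\tf_i$ thus has integer coordinates
and length at most one. It is zero or, up to sign, another of the classes.
\end{proof}

We write $\Ba$ for this set of classes, with signs ignored, and $B=\Ba/z$. If $b$ is the
class of $z^nx_c$, we put $\ind b=n$. By (W3), $M_\Q$ specializes to $\hD$.

We shall apply results on global bases that are usually stated for crystal bases without
signs. Their proofs involve the Kashiwara operators for one $i$ at a time, and for a fixed
$i$ the signs can be removed along each string. So they apply to $M$ without change.

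\subsection{The global basis}

Let $\T_n=\sum_{m\ge n}U_\Q(v\ot z^mu)$.

\begin{prop}\label{FIL}
The map $\pi_n$ induces a bijection $\T_n/\T_{n+1}\to V(\La^*)_\Q$.
\end{prop}
\begin{proof}
We may take $n=0$. The operators $T_i$ act invertibly on $Y=\T_0/\T_1$, which a priori may
have torsion. It is generated by the class $\eta$ of $v\ot u$.

Let $g\in w\W_J$ and $m\ge1$, and suppose that $\beta=g\alpha_i$ is positive. Then
$T_g(e_i^{(m)})$ lies in $U^+_\Q$, and
\begin{equation}\label{ROOT}
T_g\,e_i^{(m)}T_g^{-1}\eta=\text{the class of }v\ot T_g(e_i^{(m)})u .
\end{equation}
The vector $T_g(e_i^{(m)})u\in M_\Q$ has weight $k\la+m\beta$. We claim that (\ref{ROOT})
vanishes in the following two cases.

(i) The classical part of $\beta$ is positive. Then $k\la+m\beta$ is not a weight of $M$.

(ii) $\beta=\delta-w_1\alpha_r$, where $w_1$ is the longest element of the stabilizer of $\la$
in $\W_0$. Then $k\la+m\beta=w_1(k\la-m\alpha_r+m\delta)$. By (W1), this weight space of $M_\Q$
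lies in $U_q(\g)_\Q z^mu$. Since $v$ is $U_q(\g)$-invariant, its tensor product with $v$ lies in $\T_1$.

The roots $w\alpha_i$, $i\in J$, are the simple roots of the system of positive roots orthogonal to
$\mu$. These are the $\alpha_i$ with $i\ne0,r$, together with $\delta-w_1\alpha_r$. So
$\eta'=T_w^{-1}\eta$ is annihilated by all $e_i^{(m)}$ with $i\in J$. Its weight $\La^*$ is
orthogonal to these $\alpha_i$, so it is annihilated by the $f_i^{(m)}$ too and is fixed by $T_i$.
Hence $\eta'=T_g^{-1}\eta$ for every $g\in w\W_J$.

As $g$ runs over this coset, $g\alpha_j$ runs over all long roots $\beta$ with $(\mu,\beta)=k$.
Among them is $\alpha+(1-(\alpha,\la))\delta$, where $\alpha$ is a long simple root of $\g$. It is
positive and falls under (i). So $e_j^{(m)}\eta'=0$ as well.

Thus $Y$ is an integrable module generated by a highest weight vector of weight $\La^*$. It is
therefore a quotient of $V(\La^*)_\Q$ \cite[23.3]{Lu}. Since $\pi$ sends $\eta'$ to the highest
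weight vector of $V(\La^*)$, the assertion follows.
\end{proof}

\begin{prop}\label{GLO}
$M$ has a global basis $\{G(b)\}_{b\in\Ba}$ with $G(zb)=zG(b)$. At $q=1$ it gives a weight
basis of $\hD$, in which the $G(b)$ with $\ind b\ge n$ span $z^nD[z]$. If $b$ is the class
of $x_c$, then $G(b)\equiv G(c)$ modulo $zD[z]$.
\end{prop}
\begin{proof}
First we show that $M_\Q=U^+_\Q[z^{\pm1}]u^-$. Let $u'$ be an extremal vector with
$\langle h_i,\wt u'\rangle\le0$. Then $U^+_\Q u'$ is stable under the $f_i^{(m)}$ and contains the
reflection of $u'$ by $s_i$. Any element of $\W_0k\la$ can be reached from any other by such
reflections \cite[\S1]{AK}. By (W1) with $m=0$, the space $U^+_\Q[z^{\pm1}]u'$ is thus the same
for all the extremal vectors $u'$ conjugate to $u$. So it is stable under $U_\Q$.

Put $F_n=\{x\in M_\Q\ ;\ v\ot x\in\T_n\}$. It contains $F_n'=\sum_{m\ge n}U^+_\Q z^mu^-$, so the
$F_n$ exhaust $M_\Q$. By (\ref{TRI}), $F_n$ has the same $\Q(q)$-span as the $z^mx_c$ with
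$m\ge n$. In particular the filtration is finite on each weight space.

By Proposition \ref{FIL}, $\pi_n$ embeds $F_n/F_{n+1}$ into
$V(\La^*)_\Q\cap U^+v^-=U^+_\Q v^-$. Already $F'_n$ maps onto this space. Hence $F_n=F_n'$, and
$F_n/F_{n+1}\simeq U^+_\Q v^-$. This isomorphism sends $Pz^nu^-$ to $Pv^-$, so it commutes with
the bar involutions. By (\ref{TRI}) it also matches the crystal lattices.

The Demazure module, with its integral form and its lattices at $q=0$ and $q=\infty$, is a
balanced triple. An extension of balanced triples is balanced. So $M$ has a global basis. It is
compatible with the $F_n$, and $\pi(v\ot G(b))=G(c)$ if $b$ is the class of $x_c$. Finally,
$F'_n$ specializes to $z^nD[z]$.
\end{proof}

\subsection{Perfectness}

For $b\in B$ put $\varepsilon(b)=\sum_i\varepsilon_i(b)\La_i$ and
$\varphi(b)=\sum_i\varphi_i(b)\La_i$.

\begin{thm}\label{KR}
The module $W^{r,c_rk}$ has a crystal pseudobase and a global basis. Its crystal $B$ is
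perfect of level $k$.
\end{thm}
\begin{proof}
Only perfectness remains. The weight $k\la$ occurs once in $B$, and all other weights are
below it.

Let $b$ be an extremal element. Then the vector dual to $G(b)$ under the polarization is an
extremal vector, and it generates $W$. By \cite[\S5]{K2}, all weights of $W$ lie in the convex
hull of $\W_0\wt b$. So $\wt b\in\W_0k\la$. This means that $B$ is a simple crystal, and therefore
$B\ot B$ is connected \cite[\S1]{AK}.

At $q=1$, the space $f_i^m\hD$ is spanned by the $G(b)$ with $\varepsilon_i(b)\ge m$. So the
quotient in (\ref{HOM}), for $X=\hD$, has as a basis the $G(b)$ with
$\varepsilon_i(b)\le\langle h_i,\La\rangle$ for all $i$. Now apply Proposition \ref{INT}. There
is no such $b$ if $\La$ has level less than $k$. If $\La$ has level $k$, there is exactly one
such $b\in B$. It must then satisfy $\varepsilon(b)=\La$ and $\varphi(b)=\sigma\La$. These are
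the conditions for perfectness.
\end{proof}

The theory of perfect crystals \cite[\S4]{KMN1} now gives the following.
\begin{itemize}
\item[(P1)] There is an energy function $H:\Ba\ot\Ba\to\Z$. It is constant on connected
components and satisfies $H(z^mb\ot z^nb')=H(b\ot b')-m+n$. It is unique up to an additive
constant, which we fix by $H(u\ot u)=N$.
\item[(P2)] There is a unique $b^\circ_s\in\Ba$ such that $u_{\La^{(s-1)}}\ot b^\circ_s$ is a
highest element of weight $\La^{(s)}$. We have
\[
B(\La^{(s-1)})\ot\Ba\simeq\bigsqcup_{n\in\Z}B(\La^{(s)}+n\delta).
\]
Under the iterated isomorphisms, each element of $B(\La^{(0)})$ has the form
$\cdots\ot b_{-1}\ot b_0$ with $b_t=b_t^\circ$ for $t\ll0$.
\end{itemize}
An element of the $n$-th component in (P2) is said to have \emph{index} $n$. By (\ref{TRI}), if
$b$ is the class of $x_c$, then $u_{k\La_0}\ot b$ has index $0$ and corresponds to $c\in B_D$.

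\section{Monomial bases}

We return to $q=1$ and put $\Phi_b=\Phi(G(b))$. For $c\in B(\La^{(s)})$ we regard $G(c)$ as a
vector of $L(\La^{(s)})\ot|\kappa+sp\rangle\subset\M_s$.

\subsection{Triangularity and ground states}

\begin{prop}\label{KER}
Suppose that $c\ot b\in B(\La^{(s)})\ot\Ba$ has positive index. Then $\Phi_bG(c)$ is a finite
linear combination of vectors $\Phi_{b'}G(c')$ of the same weight, with $\wt c'>\wt c$. If $c$
belongs to a Demazure crystal, so do these $c'$. In particular, $\Phi_b\omega_s=0$ if
$u_{\La^{(s)}}\ot b$ has positive index.
\end{prop}
\begin{proof}
Put $\La=\La^{(s)}$ and $\La'=\La^{(s+1)}$. The module $V(\La)\ot M$ has a global basis
$G(c\ot b)$ \cite[\S2.7]{K3}. Its bar involution is given by the quasi-$R$-matrix, which acts
on the first factor through $U^+$. Hence
\begin{equation}\label{GCB}
G(c\ot b)=G(c)\ot G(b)+\sum_{\wt c'>\wt c}\theta_{c'b'}\,G(c')\ot G(b'),
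\qquad\theta_{c'b'}\in q\Q[q],
\end{equation}
where $c'$ stays in any Demazure crystal containing $c$.

We use the following result \cite[\S2.8]{K3}. If a $U^+$-submodule is spanned by a part of the
global basis, then so is the $U$-module it generates, and the new part is obtained from the old
one by applying the $\tf_i$. Apply this to the sum of the weight spaces of weights
$\nu\not\le\La'$. We find that the $G(c\ot b)$ of positive index span a submodule.

Let $Y\subset L(\La)\ot\hD$ be its specialization. The weights of $Y/\sum f_iY$ are those of
the highest elements, namely $\La'+n\delta$ with $n>0$. So $Y$ has no nonzero map to
$L(\La'-n\delta)$ for $n\ge0$. By 2.2 (a) and (c), the map $a\ot x\mapsto\Phi(x)a$ vanishes on
$Y$. Apply it to (\ref{GCB}).
\end{proof}

\begin{prop}\label{GS}
The vector $\Phi_{b_s^\circ}\omega_{s-1}$ is a nonzero multiple of $\omega_s$, and
$H(b_s^\circ\ot b_{s+1}^\circ)=0$.
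\end{prop}
\begin{proof}
The first assertion follows from (\ref{HOM}), applied to the nonzero intertwiner given by $\Phi$.

For the second we may take $s=1$. We first make a remark. Suppose that $\Phi_b\omega_t$ is
nonzero and has weight in $\W\La^{(t+1)}$. Then $u_{\La^{(t)}}\ot b$ has index $0$. Indeed, the
index is not positive by Proposition \ref{KER}. It is not negative because this weight does
not occur in $B(\La^{(t+1)}+n\delta)$ for $n<0$.

By (\ref{VO}), there is an $n$ such that $\omega'=\Phi(z^nu)\omega_0$ and
$\omega''=\Phi(z^{n-N}u)\omega'$ are nonzero, with weights in $\W\La^{(1)}$ and $\W\La^{(2)}$. By the
remark, $c=u_{\La^{(0)}}\ot z^nu$ is an extremal element of $B(\La^{(1)})$.

Let $g$ be the shortest element with $\wt c=g\La^{(1)}$. A positive root $\beta$ with
$(\wt c,\beta)<0$ also satisfies $(\la,\beta)<0$. So the tensor product rule gives
\[
S_g^{-1}(c\ot z^{n-N}u)=u_{\La^{(1)}}\ot b,\qquad b=S_g^{-1}(z^{n-N}u).
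\]
Acting on $\omega''$ by a lift of $g^{-1}$ to the Kac--Moody group, we see that $\Phi_b\omega_1$
is nonzero and has weight in $\W\La^{(2)}$. By the remark, $c\ot z^{n-N}u$ has index $0$.

Therefore $u_{\La^{(0)}}\ot z^nu\ot z^{n-N}u$ is connected to
$u_{\La^{(0)}}\ot b_1^\circ\ot b_2^\circ$. The value of $H$ on the last two factors is constant on
connected components, and $H(z^nu\ot z^{n-N}u)=0$.
\end{proof}

We normalize the $\omega_s$ so that $\Phi_{b_s^\circ}\omega_{s-1}=\omega_s$. Proposition \ref{GS}
and (P1) give the following rule.
\begin{equation}\label{IND}
\text{If $c=u_{\La^{(s)}}\ot b$ has index $0$, then $c\ot b'$ has index $H(b\ot b')$.}
\end{equation}
In particular,
\begin{equation}\label{INI}
\Phi_b\omega_s=0\qquad\text{if }H(b_s^\circ\ot b)>0 .
\end{equation}

\subsection{Quadratic relations and normal-ordering rules}

\begin{dfn}
A product $\Phi_{b_s}\cdots\Phi_{b_2}\Phi_{b_1}$ is normal-ordered if $H(b_t\ot b_{t+1})\le0$
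for $1\le t<s$.
\end{dfn}

We write $b\prec b'$ if $\ind b<\ind b'$, or if $\ind b=\ind b'$ and $\wt b<\wt b'$.

\begin{prop}\label{QUA}
If $H(b_1\ot b_2)>0$, there is a homogeneous relation
\begin{equation}\label{NOR}
\Phi_{b_2}\Phi_{b_1}=\sum_{b_1'\succ b_1}C_{b_1'b_2'}\,\Phi_{b_2'}\Phi_{b_1'},
\qquad C_{b_1'b_2'}\in\C,
\end{equation}
valid on every $\M$. Only finitely many terms act nontrivially on a given vector.
\end{prop}
\begin{proof}
By 2.2 (b) we may assume that $\ind b_1=0$, so that $b_1$ is the class of some $x_c$.
We work first in $A$. By (\ref{VAC}) and Proposition \ref{GLO}, $\Phi_{b_1}\omega_0=G(c)$. By
(\ref{IND}), $c\ot b_2$ has positive index. Proposition \ref{KER}, applied to the Demazure
crystal $B_D$, now gives a finite sum
\[
\rho=\Phi_{b_2}\Phi_{b_1}-\sum_{\ind b_1'=0,\ \wt b'_1>\wt b_1}C_{b_1'b_2'}\Phi_{b_2'}\Phi_{b_1'}
\]
with $\rho\,\omega_0=0$.

Call a product of two operators \emph{negligible} if one of its factors lies in $\Phi(zD[z])$.
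Modulo negligible products we can write
\[
\rho=\sum_i\Phi(z^{-m_i}x'_i)\Phi(x_i),\qquad x_i,x_i'\in D,\quad m_i\ge0 .
\]
Negligible products annihilate $\omega_0$, by (\ref{VAC}) and Proposition \ref{COMM}. So this
sum annihilates $\omega_0$ too. By the state--field correspondence,
\[
\sum_i\frac1{m_i!}\,\Phi_{x'_i}^{(m_i)}(\zeta)\,\Phi_{x_i}(\zeta)=0
\]
on every $\M$, where the superscript denotes the derivative. The constant term of this identity is
\[
\sum_i\sum_{n\in\Z}\binom{m_i+n}{m_i}\Phi(z^{-m_i-n}x_i')\Phi(z^nx_i)=0 .
\]
The binomial coefficient vanishes for $-m_i\le n<0$. The terms with $n>0$ or $n<-m_i$ are
negligible. Hence $\rho$ equals a locally finite sum of negligible products. In each of them,
move the factor from $\Phi(zD[z])$ to the right. That factor is a combination of $\Phi_{b}$ with
$\ind b>0$, and such $b$ satisfy $b\succ b_1$.
\end{proof}

Let $\R=\bigoplus_{s\ge0}\R_s$ be the algebra generated by the $\Phi_b$, graded by the number of
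factors.

\begin{prop}\label{SPAN}
The space $\R\omega_0$ is spanned by the vectors $\Phi_{b_s}\cdots\Phi_{b_1}\omega_0$ in which the
product is normal-ordered and $H(b_0^\circ\ot b_1)\le0$.
\end{prop}
\begin{proof}
By (\ref{INI}) and Proposition \ref{COMM}, a monomial vanishes on $\omega_0$ unless
$H(b_0^\circ\ot b_t)\le0$ for all $t$. There are only finitely many such sequences
$(b_1,\dots,b_s)$ of given length and weight. If $H(b_t\ot b_{t+1})>0$, apply (\ref{NOR}). This
keeps $b_1,\dots,b_{t-1}$ and increases $b_t$. So the sequence increases lexicographically, and the
process terminates.
\end{proof}

\subsection{Paths}

The spaces $\R_s\omega_{-s}\subset\M_0$ increase with $s$, by Proposition \ref{GS}.

\begin{prop}\label{EXH}
We have $\bigcup_s\R_s\omega_{-s}=\M_0$.
\end{prop}
\begin{proof}
Let $\M'$ be the union. It is stable under all the $e_i$. By (\ref{VO}),
$\Phi_u(\zeta_1)\cdots\Phi_u(\zeta_s)\omega_{-s}$ equals, up to a monomial in the $\zeta_i$,
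\[
\prod_{i<i'}(\zeta_i-\zeta_{i'})^N\,
\exp\Bigl(\sum_{n>0}\frac{\gamma_{-n}}n(\zeta_1^n+\cdots+\zeta_s^n)\Bigr)\,v_s\ot|\kappa\rangle .
\]
Here $v_s\in L(\La)$ is an extremal vector, whose classical weight differs from $sk\la$ by a
bounded amount. The products of power sums of degree at most $s$ are linearly independent.
Hence $\M'$ contains $Q(\gamma_{-1},\gamma_{-2},\dots)(v_s\ot|\kappa\rangle)$ for every polynomial
$Q$ of degree at most $s$, where $\deg\gamma_{-n}=n$.

The Demazure modules generated by the $v_s$ exhaust $L(\La)$. Indeed, the lengths of the
corresponding elements of $\W$ tend to infinity. Since proper parabolic subgroups of $\W$ are
finite, any fixed element of $\W$ is below all sufficiently long ones in the Bruhat order.

Let $\Fo^{<m}\subset\Fo_\kappa$ be the span of the vectors of degree less than $m$. Suppose that
$L(\La)\ot\Fo^{<m}\subset\M'$, and let $Q$ be homogeneous of degree $m$. Modulo
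$L(\La)\ot\Fo^{<m}$, the vector above is $v_s\ot Q(pa_{-1},pa_{-2},\dots)|\kappa\rangle$. So this vector
lies in $\M'$ for all $s\ge m$. Applying the $e_i$ and letting $s$ grow, we obtain
$L(\La)\ot\Fo^{<m+1}\subset\M'$. The assertion follows by induction on $m$.
\end{proof}

A \emph{path} is a sequence ${\bf b}=(b_t)_{t\le0}$ in $\Ba$ such that
\begin{itemize}
\item[(i)] $b_t=b_t^\circ$ for $t\ll0$;
\item[(ii)] $H(b_{t-1}\ot b_t)\le0$ for all $t$.
\end{itemize}
The semi-infinite monomial (\ref{MON}) is defined to be
\[
\omega_{\bf b}=\Phi_{b_0}\Phi_{b_{-1}}\cdots\Phi_{b_{1-s}}\omega_{-s}\qquad(s\gg0).
\]
It does not depend on $s$.

For comparison, take $\g=sl_2$. Then $p^2=k/2$ and $N=k$. If $b_a$ denotes the element of weight
$k-2a$, we have $H(b_{a'}\ot b_a)=k-\min(a,k-a')$. So (ii) becomes the condition in (\ref{FM}).

\begin{thm}\label{MAIN}
Let $\g$ be a simple Lie algebra, $r$ a node of its Dynkin diagram, and $k\ge1$. Let $\La$ be a
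dominant integral weight of level $k$, and let $(\la,\La)+p\kappa\in\Z$.
\begin{itemize}
\item[\rm(1)] The vectors $\omega_{\bf b}$, where ${\bf b}$ runs over all paths, form a basis of
$L(\La)\ot\Fo_\kappa$.
\item[\rm(2)] The vectors in Proposition \ref{SPAN} form a basis of $\R\omega_0$.
\item[\rm(3)] The space $\R\omega_0$ is the quotient of the symmetric algebra of $\hD$ if $N$ is
even, or of the exterior algebra if $N$ is odd, by the linear relations {\rm(\ref{INI})} with $s=0$
and the quadratic relations {\rm(\ref{NOR})}.
\end{itemize}
\end{thm}
\begin{proof}
Apply Proposition \ref{SPAN} to each $\omega_{-s}$. Together with Proposition \ref{EXH}, this shows
that the $\omega_{\bf b}$ span $\M_0$.

Call a path reduced if equality holds in (ii) for all $t$. By (P2) and (\ref{IND}), the reduced
paths are in weight-preserving bijection with $B(\La)$. By (P1), every path can be written
uniquely as $(z^{-n_t}b'_t)_{t\le0}$, where $(b'_t)$ is reduced and $n_0\ge n_{-1}\ge\cdots$ is a
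partition. Therefore
\[
\sum_{\bf b}e^{\wt\omega_{\bf b}}
=\frac{\operatorname{ch}L(\La)}{\prod_{n\ge1}(1-e^{-n\delta})}=\operatorname{ch}\M_0 .
\]
The weight spaces are finite-dimensional, so (1) follows.

The vectors of length $s$ in Proposition \ref{SPAN} are a part of the basis (1) for $\M_s$. This
proves (2). The proof of Proposition \ref{SPAN} uses only the relations listed in (3). So the same
monomials span the quotient described there, and (3) follows from (2).
\end{proof}

\end{document}
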